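\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cI}{\mathcal I}
\newcommand{\fd}{\mathfrak d}
\newcommand{\dd}{\mathrm d}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{\bf Extensive chaos in random non-gradient autonomous ODE's on a sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider $N$ autonomous ODE's on a sphere, coupled by independent homogeneous Gaussian polynomials of any fixed degree $p\ge2$. We prove that, with probability tending to one, the flow has topological entropy of order $N$ and an ergodic invariant measure with order $N$ positive Lyapunov exponents. On the orbits carrying this measure, the autocorrelation predicted by dynamical mean-field theory persists forever. There is no noise, and time tends to infinity at fixed $N$. The result survives every perturbation that is small on a scale independent of $N$. It therefore holds in an open region of parameters of the non-relaxational spherical model whose equilibria were counted by Fyodorov, while in a strong magnetic field the entropy of that model is zero. Whether chaos persists up to the topology trivialization threshold remains open.
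\end{abstract}

\section{Introduction}

A large system of nonlinear ODE's with random coefficients is a standard caricature of an ecosystem, a neural network or a driven glass. Since the work of May \cite{May} and of Sompolinsky, Crisanti and Sommers \cite{SCS}, such systems are expected to have two regimes. With weak couplings all motion dies out. With strong non-gradient couplings the motion should be chaotic, and the chaos should be \emph{extensive}: the entropy and the number of positive Lyapunov exponents should be proportional to the dimension $N$.

Wainrib and Touboul \cite{WT} proposed to approach this dynamical complexity by counting equilibria. The mean count was found by Fyodorov and Khoruzhenko \cite{FK} for a Euclidean model, and by Fyodorov \cite{Fy} for the spherical model of Cugliandolo, Kurchan, Le Doussal and Peliti \cite{CKDP}. On the sphere it is exponentially large in a weak magnetic field and tends to two above a threshold. The equilibria have since been classified by stability \cite{Ga,BFK}. Their number has been shown to concentrate in pure models \cite{Ki}, and its typical value has been studied in \cite{LLR}.

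These counts do not decide whether the flow is chaotic. A gradient flow can have exponentially many equilibria and still has zero entropy. Moreover, the calculations of Fournier, Pacco, Ros and Urbani \cite{FPRU} indicate that the chaotic motion stays away from the equilibria.

The evidence for chaos comes from simulations \cite{EWA} and from dynamical mean-field theory. That theory predicts the autocorrelation and the top Lyapunov exponent \cite{SCS,FPRU,FU}. For neural networks it now predicts the whole Lyapunov spectrum, under assumptions on the exchange of limits \cite{Cl,WD}. Rigorous derivations of mean-field equations, such as \cite{BDG}, let $N\to\infty$ on a bounded time interval. They cannot distinguish chaos from a long transient, since entropy is defined by letting $t\to\infty$ at fixed $N$. Chaos has been proved for some high-dimensional systems driven by noise \cite{BBP}, and for random Beltrami fields in dimension three, where a horseshoe occurs somewhere in a large volume \cite{EPR}. We know of no earlier proof, even of positive entropy, for a noiseless flow of the above mean-field type in high dimension.

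In this paper we prove extensive chaos for the spherical model. The difficulty is that finitely many random coefficients must control an infinite time. We overcome it by making all probabilistic estimates uniform over short analytic arcs. There are so few such arcs that one event of high probability covers them all. On this event an arc whose past obeys the mean-field equations is stretched into many new arcs, and almost all of these continue to obey the equations. This step can be repeated forever. A second uniform estimate shows that no subspace of small proportional dimension can avoid expansion along all the new arcs. It yields volume growth at a rate proportional to $N$, which Yomdin's theorem converts into entropy.

\section{Model definition and main results}

We rescale the sphere of \cite{Fy} to the unit sphere of $\R^N$ and absorb the magnetic field into $f$. The equations are
\begin{equation}\label{flow}
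\dot x=F(x)=f(x)-\lambda(x)x,\qquad \lambda(x)=x\cdot f(x),
\end{equation}
and $\varphi^t$ denotes their flow. In \cite{Fy} the field $f$ is centred Gaussian with
\[
N\,\mathbb E f_k(x)f_l(y)=\delta_{kl}\big(\sigma^2+\Phi_1(x\cdot y)\big)+x_ly_k\Phi_2(x\cdot y).
\]
The parameter $\tau=\Phi_2(1)/\Phi_1'(1)$ equals one for gradient flows. The mean number of equilibria is exponentially large when $\sigma^2<\sigma_c^2=\Phi_1'(1)-\Phi_1(1)$.

Fix an integer $p\ge2$ and put
\[
\kappa=p-1,\qquad \nu=\frac2\kappa,\qquad \Phi(u)=\frac{p+1}2u^p,\qquad \psi(x)=\sqrt{\frac{p+1}2}\;x^{\otimes p}.
\]
Let $W:(\R^N)^{\otimes p}\to\R^N$ have independent $\mathcal N(0,1/N)$ entries. We study (\ref{flow}) with
\[
f(x)=W\psi(x)+g(x),\qquad \|g\|:=\sup\{|g(z)|:z\in\C^N,\ |z|\le3\},
\]
where $g$ is any real polynomial map and may depend on $W$. For $g=0$ this is the model with $\Phi_1=\Phi$ and $\Phi_2=\sigma=0$. The factor $(p+1)/2$ only fixes the unit of time. The stationary mean-field autocorrelation is the decaying solution of $S-S''=\Phi(S)$ with $S(0)=1$, namely
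\[
S(t)=\cosh(\kappa t/2)^{-\nu}.
\]
We write w.h.p.\ for ``with probability tending to one as $N\to\infty$''. Entropies are per unit time.

\begin{theorem}\label{main}
For each $p\ge2$ there are $c,C>0$ with the following property. For every $\eps>0$ there is $\eps_0>0$ such that w.h.p., for all $g$ with $\|g\|\le\eps_0$, the flow (\ref{flow}) has a compact invariant set $X$ for which:
\begin{enumerate}
\item[(i)] $cN\le\htop(\varphi|_X)\le\htop(\varphi)\le CN$;
\item[(ii)] $X$ carries an ergodic invariant measure with entropy at least $cN$ and with at least $cN$ Lyapunov exponents larger than $c$;
\item[(iii)] for every $x\in X$ and $|t|\le1/\eps$,
\[
|x\cdot\varphi^tx-S(t)|\le\eps,\qquad |\lambda(x)-1|\le\eps,\qquad \big||F(x)|^2-\kappa/2\big|\le\eps .
\]
\end{enumerate}
\end{theorem}

Since $\eps_0$ does not depend on $N$, the perturbation may contain a magnetic field, a gradient part and terms of other degrees. Consider for instance the explicit example of \cite{Fy},
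\begin{equation}\label{example}
f_k(x)=h_k+\sum_j(V_{kj}+\alpha_1V_{jk})x_j+\sum_{n,m}\big(V_{knm}+\alpha_2(V_{nkm}+V_{nmk})\big)x_nx_m ,
\end{equation}
where $h_k,V_{kj},V_{knm}$ are independent centred Gaussians of variances $\sigma^2/N$, $J_1^2/N$, $J_2^2/N$.

\begin{corollary}\label{cor}
There are absolute constants $c,C>0$ such that the flow defined by (\ref{example}), with $J_2>0$, has the following properties w.h.p.
\begin{enumerate}
\item[(a)] If $\sigma+(1+|\alpha_1|)J_1+|\alpha_2|J_2\le cJ_2$, then $cJ_2N\le\htop\le CJ_2N$.
\item[(b)] If $\sigma\ge C\big((1+|\alpha_1|)J_1+(1+|\alpha_2|)J_2\big)$, then the non-wandering set consists of two equilibria and $\htop=0$.
\end{enumerate}
\end{corollary}

\subsection{Discussion and open problems}

Corollary \ref{cor} shows that the magnetic field trivializes the dynamics as well as the set of equilibria. Part (b) is elementary, and the content lies in part (a). By Theorem \ref{main}(iii) the speed on $X$ is close to $\sqrt{\kappa/2}$. Thus $X$ stays at a distance of order one from every equilibrium, in agreement with \cite{FPRU}.

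We do not prove chaos in the whole region $\sigma<\sigma_c$, $|\tau|<1$. Our analysis of the mean-field equations uses the homogeneity of $\Phi$ and reaches only a neighbourhood of each pure model, of a size that we do not compute. We also do not show that $X$ attracts a set of positive volume. Two further questions are whether $\htop/N$ converges, and whether $\htop$ vanishes for all $\sigma>\sigma_c$.

In the proofs $c,C$ denote positive constants depending only on $p$. Parameters are chosen in the following order: an absolute integer $B$ (Section \ref{s:vol}); $T_0$ and $\delta$ (Section \ref{s:tree}); a long time $T$ (Sections \ref{s:exp} and \ref{s:vol}); a depth $J$; then $\eps_0$; and finally $N$. Once $B,T_0,\delta$ are fixed, $c$ and $C$ may depend on them. They never depend on $T$ or $J$, except in the final bounds of Theorem \ref{main}, where $T=T(p)$.

\section{Mean-field equations along analytic arcs}

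A standard net argument shows that w.h.p.\ $|u\cdot W(x_1\otimes\dots\otimes x_p)|\le C$ for all unit vectors $u,x_i$. We work on this event $\Omega_0$ and assume $\|g\|\le1$. Extend the dot product bilinearly to $\C^N$. By Cauchy's estimates, a constant $\Lambda=\Lambda(p)\ge3\sqrt{\Phi'(1)}+2$ bounds $f$, $F$ and their first two derivatives on the complex ball of radius $2$.

For two orbits $x_a,x_b$ on the sphere write
\[
\lambda_a(t)=\lambda(x_a(t)),\qquad Q_{ab}(t,s)=x_a(t)\cdot x_b(s),\qquad \cE(x,y)=f(x)\cdot f(y)-\Phi(x\cdot y).
\]
Equation (\ref{flow}) gives the exact identity
\begin{equation}\label{mf}
(\partial_t+\lambda_a(t))(\partial_s+\lambda_b(s))Q_{ab}=\Phi(Q_{ab})+\cE(x_a(t),x_b(s)).
\end{equation}
The mean-field equation is (\ref{mf}) without $\cE$. Every orbit extends holomorphically to $|\mathrm{Im}\,t|<1/\Lambda$ with norm at most $2$. By Montel's theorem, any sequence of functions $\lambda_a,Q_{ab}$, taken in any dimensions and with any time shifts, has a subsequence that converges locally, with all derivatives, to real-analytic limits. All limits of these functions below are taken in this sense.

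Let $I=[-\frac12,\frac12]$. An \emph{arc} is a map $\gamma$ into $\C^N$, holomorphic near the closed unit disc and bounded by $2$ on it, that sends real points to the sphere.

\begin{lemma}\label{iso}
For every large $H$ there is $\eps_0>0$ such that the following holds w.h.p. For every $g$ with $\|g\|\le\eps_0$ and every arc $\gamma$, there is a symmetric operator $\Delta$ on $(\R^N)^{\otimes p}$ with
\[
\|\Delta\|_{\HS}\le H^3,\qquad |\cE(x,y)-\psi(x)\cdot\Delta\psi(y)|\le e^{-H}
\]
for all $x,y$ in the tube $\{\varphi^t\gamma(a):a\in I,\ |t|\le H\}$.

If $g=0$ and $\gamma$ is deterministic, then $\cE(x,y)$ and $f(x)\cdot\gamma(a)$ tend to zero in probability, uniformly over $x,y$ in the tube and $a\in I$.
\end{lemma}

\begin{proof}
We use the conditioning technique of \cite{Bo}. Fix a deterministic arc. Run the Euler scheme for $g=0$, in both time directions, from a grid in $\gamma(I)$. This gives points $y_1,\dots,y_n$, with $n$ independent of $N$, that on $\Omega_0$ approximate the tube within $e^{-2H}$. Each $y_i$ is determined by the earlier values $W\psi(y_j)$. Gram--Schmidt applied to the $\psi(y_i)$ gives orthonormal tensors $\omega_1,\dots,\omega_n$, where in case of linear dependence we choose any new direction. Since $\omega_i$ is determined by $W\omega_1,\dots,W\omega_{i-1}$, the vectors $W\omega_i$ are independent $\mathcal N(0,\mathrm{Id}/N)$. Put
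\[
\Delta=\sum_{i,j}(W\omega_i\cdot W\omega_j-\delta_{ij})\,\omega_i\otimes\omega_j .
\]
For $g=0$ we have $\cE(y_i,y_j)=\psi(y_i)\cdot\Delta\psi(y_j)$. The second assertion follows from the law of large numbers, because the mesh can be arbitrarily fine.

Regard $\Delta$ as an $n\times n$ matrix. If $A$ is symmetric with $\|A\|_{\HS}=1$, diagonalizing $A$ gives $\mathbb E\exp(\frac N4\operatorname{tr}A\Delta)\le e^{N/8}$. A $\frac12$-net of such matrices yields
\[
\mathbb P(\|\Delta\|_{\HS}>H^3)\le5^{n^2}e^{-N(H^3-1)/8}.
\]
An arc is determined on $I$, within $e^{-(\Lambda+2)H}$, by $CH$ real Taylor coefficients known within $e^{-CH}$. So the arcs have a net of this accuracy with at most $e^{CH^2N}$ elements. For large $H$ a union bound covers the whole net. By Gronwall's inequality, for small $\eps_0$ the tube of any arc under any $g$ lies within $Ce^{-2H}$ of the Euler points of an arc in the net. The resulting error is at most $CH^3e^{-2H}\le e^{-H}$.
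\end{proof}

Our construction starts from the arcs
\[
\gamma_w(z)=\sqrt{1-|w|^2}\,(e_1\cos\delta z+e_2\sin\delta z)+w,\qquad w\perp e_1,e_2,
\]
where $\delta$ and $w$ are small. From now on $x_a(t)=\varphi^t\gamma_w(a)$ for $a\in I$.

\begin{lemma}\label{start}
Let $g=0$ and $w=0$. In probability, uniformly in $a\in I$ and on bounded intervals of nonnegative times,
\[
\lambda_a\to\bar\lambda,\qquad Q_{aa}\to\bar Q,\qquad |\partial_ax_a|\to\delta\bar v ,
\]
where the functions $\bar\lambda,\bar Q,\bar v$ depend only on $p$. As $\min(t,s)\to\infty$ we have $\bar\lambda(t)\to1$, $\bar Q(t,s)-S(t-s)\to0$ and $\bar Q(t,s)=O(e^{-|t-s|/2})$. Moreover $\bar v(t+s)\ge ce^{2\kappa s/5}\bar v(t)>0$ for $t,s\ge0$.
\end{lemma}

\begin{proof}
By Lemma \ref{iso}, every limit satisfies (\ref{mf}) without $\cE$, together with $(\partial_t+\lambda_a)Q_{ab}(t,0)=0$. Put $r_a=\exp\int_0^t\lambda_a$ and $\theta_a=\int_0^tr_a^{-\kappa}$. As a function of $\theta=\theta_a(t)$ and $\theta'=\theta_b(s)$, the product $\Gamma=r_ar_bQ_{ab}$ solves $\Gamma_{\theta\theta'}=\Phi(\Gamma)$. It equals $q=\cos\delta(a-b)$ on the axes. Uniqueness for this Goursat problem gives
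\[
\Gamma=q\,G(q^\kappa\theta\theta'),\qquad (zG')'=\Phi(G),\quad G(0)=1,
\]
with $G$ regular at $0$. In particular $r^2=G(\theta^2)$, which determines the limit. The second derivatives $\partial_a^2x_a$ are bounded on bounded time intervals. Hence $|\partial_ax_a|$ converges too, and $\bar v^2=1+\kappa\theta^2G'(\theta^2)/G(\theta^2)$.

The function $G$ increases and blows up at a finite point $z_*$. From $((zG')^2)'=2z\Phi(G)G'$ we get, as $z\uparrow z_*$,
\[
G'\sim z_*^{-1/2}G^{(p+1)/2},\qquad G^{-\kappa/2}\sim\tfrac\kappa2z_*^{-1/2}(z_*-z).
\]
Put $\xi=\sqrt{z_*}-\theta$. Then $\xi\to0$ as $t\to\infty$, and
\[
\dot\xi\sim-\kappa\xi,\qquad \bar\lambda=\frac{\theta G'}{G^{(p+1)/2}}\to1,\qquad \bar v^2\asymp r^\kappa,\qquad \bar Q(t,s)\sim\Big(\frac{2\sqrt{\xi(t)\xi(s)}}{\xi(t)+\xi(s)}\Big)^{\nu}.
\]
These relations give all the claims.
\end{proof}

\section{Rigidity of the stationary solution}

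The mean-field equation with $\lambda_a=\lambda_b=1$ has the solutions
\begin{equation}\label{QD}
Q^D(t,s)=\Big(\frac{2\sqrt{\xi\zeta}}{\xi+\zeta+D}\Big)^{\nu},\qquad \xi=e^{-\kappa t},\quad\zeta=e^{-\kappa s}.
\end{equation}
Here $Q^0=S(t-s)$. For $D>0$, $Q^D$ describes two orbits that coincide in the remote past and become orthogonal in the future.

\begin{lemma}\label{rigid}
There is $\eta_0>0$ with the following property. Let $\lambda$ and $Q$ be smooth, with $(\partial_t+\lambda(t))(\partial_s+\lambda(s))Q=\Phi(Q)$ on $(-\infty,0]^2$.
\begin{enumerate}
\item[(a)] If $Q$ is symmetric, $Q(t,t)=1$, $|\lambda-1|\le\eta_0$ and $|Q-Q^0|\le\eta_0$, then $\lambda=1$ and $Q=Q^0$.
\item[(b)] If $\lambda=1$ and $|Q-Q^0|\le Ce^{c\min(t,s)}$, then $Q=Q^D$ for some real $D$ and all sufficiently negative $t,s$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Put $r(t)=\exp\int_0^t\lambda$ and $\xi(t)=1+\kappa\int_t^0r^{-\kappa}$. Since $r^{-\kappa}=1+\kappa\int_t^0\lambda r^{-\kappa}$, we have $\xi r^\kappa=1+O(\eta_0)$ and $\dot\xi/\xi=-\kappa+O(\eta_0)$. In the variables $\xi=\xi(t)$, $\zeta=\xi(s)$, the function $\Gamma=r(t)r(s)Q$ solves
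\[
\Gamma_{\xi\zeta}=\beta\Gamma^p\quad\text{on }[1,\infty)^2,\qquad \beta=\nu(\nu+1)/4 .
\]
So does $\Gamma_0=2^\nu(\xi+\zeta)^{-\nu}$. The difference $Z=\Gamma-\Gamma_0$ satisfies $|Z|\le\eta(\xi\zeta)^{-\nu/2}$ with $\eta=O(\eta_0)$. Both solutions vanish at infinity, so both satisfy $\Gamma=\beta\,\cI\Gamma^p$, where $\cI=\int_\xi^\infty\!\int_\zeta^\infty$.

We first improve the decay of $Z$. Let $m(v)\le\eta$ be the supremum of $(\xi\zeta)^{\nu/2}|Z|$ on the ray $\xi/\zeta=e^{\kappa v}$. The integral equation gives
\begin{equation}\label{mv}
m(v)\le C\int e^{-|v-v'|}\big(e^{-\kappa|v'|}+m(v')^\kappa\big)m(v')\,dv' .
\end{equation}
Hence $m\le C\eta e^{-3|v|/4}+C\eta\,e^{-|\cdot|}*m$. For small $\eta$, iteration gives $m\le C\eta e^{-3|v|/4}$. Inserting this in (\ref{mv}) gives $m\le C\eta e^{-|v|}$. In the norms $\|Y\|_j=\sup(\xi+\zeta)^j|Y|$, this says $\|Z\|_\nu\le C\eta$.

Let $Z_i=(\partial_\xi-\partial_\zeta)^i\Gamma$, and note that $\partial_\xi-\partial_\zeta$ annihilates $\Gamma_0$. Differentiating the integral equation gives $\|Z_1\|_{\nu+1}\le C\eta$, $\|Z_2\|_{\nu+2}<\infty$, and
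\[
Z_1=\mathcal KZ_1,\qquad Z_2=\mathcal KZ_2+p\kappa\beta\,\cI(\Gamma^{p-2}Z_1^2),\qquad \mathcal KY:=p\beta\,\cI(\Gamma^\kappa Y).
\]
Since $p\beta\Gamma_0^\kappa=(\nu+1)(\nu+2)(\xi+\zeta)^{-2}$, we have
\begin{equation}\label{contr}
\|\mathcal KY\|_j\le(1+C\eta)\frac{(\nu+1)(\nu+2)}{j(j+1)}\|Y\|_j .
\end{equation}
Taking $j=\nu+2$ gives $\|Z_2\|_{\nu+2}\le C\|Z_1\|_{\nu+1}^2$. By symmetry $Z_1$ vanishes on the diagonal. Integration along the lines $\xi+\zeta=\mathrm{const}$ then gives $\|Z_1\|_{\nu+1}\le\|Z_2\|_{\nu+2}$. For small $\eta$ these inequalities force $Z_1=0$.

Thus $\Gamma$ is a positive decaying function of $\xi+\zeta$ that solves $\Gamma''=\beta\Gamma^p$. It follows that $\Gamma=2^\nu(\xi+\zeta+D)^{-\nu}$. The condition $\Gamma(1,1)=1$ gives $D=0$. Then $r^2=\Gamma(\xi,\xi)$ gives $\dot\xi=-\kappa\xi$, so $\lambda=1$ and $Q=Q^0$.

(b) After a time shift, $|Z|\le\eta(\xi\zeta)^{-\nu/2-c'}$, with $c'>0$ fixed and $\eta$ as small as we wish. Inequality (\ref{mv}) remains true if the increasing weight $(\xi\zeta)^{c'}$ is included in the definition of $m$. Since $2\xi\zeta\ge\xi+\zeta$, we obtain $\|Z\|_{\nu+c'}<\infty$ and then $\|Z_1\|_{\nu+1+c'}<\infty$. For small $\eta$, (\ref{contr}) with $j=\nu+1+c'$ gives $Z_1=0$. As before, $\Gamma=2^\nu(\xi+\zeta+D)^{-\nu}$.
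\end{proof}

\section{Orbits that obey the mean-field equations forever}\label{s:tree}

Let $T_0$ be a large integer and $\delta=e^{-\Lambda T_0}/4$. Call an arc \emph{admissible} if $|\gamma'-v|\le\delta/2$ on the unit disc, for some real vector $v$ of length $\delta$. The complex flow of such an arc stays in the ball of radius $2$ up to time $T_0$. Call the arc \emph{expanding} if in addition $|(\varphi^{T_0}\gamma)'|\ge e^{\kappa T_0/4}\delta$ on $I$. The next lemma is a simple form of the reparametrization of curves in \cite{Yo,Bu}.

\begin{lemma}\label{split}
If $T_0$ is large, every expanding arc $\gamma$ has $B+1$ admissible \emph{children} $z\mapsto\varphi^{T_0}\gamma(c_i+r_iz)$, where $c_i\in[-\frac14,\frac14]$ and
\begin{equation}\label{geom}
|c_i-c_j|\ge\frac1{8B}\quad(i\ne j),\qquad \tfrac13e^{-\Lambda T_0}\le r_i\le\frac1{100B^2}.
\end{equation}
\end{lemma}

\begin{proof}
The derivative $v=(\varphi^{T_0}\gamma)'$ is bounded by $2\delta e^{\Lambda T_0}$ on the disc. Its Taylor polynomial $P$ of some degree $d=O(T_0)$ therefore satisfies $|v-P|\le\delta$ on $|z|\le\frac12$. Take $B+1$ intervals in $[-\frac14,\frac14]$ with lengths and gaps $1/(8B)$. Let $c_i$ maximize $|P|$ on the $i$th interval, and put $r_i=\delta/|P(c_i)|$. Then $\frac13e^{-\Lambda T_0}\le r_i\le2e^{-\kappa T_0/4}$. Markov's inequality for polynomials gives $|P^{(j)}(c_i)|\le(16Bd^2)^j|P(c_i)|$. Hence, for $|z|\le1$ and large $T_0$,
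\[
|r_iv(c_i+r_iz)-r_iP(c_i)|\le\delta\big(r_i+e^{16Bd^2r_i}-1\big)\le\delta/2.\qedhere
\]
\end{proof}

We grow a tree of admissible arcs from the root $\gamma_w$. A node $o$ of level $j$ has time $t_o=jT_0$ and arc $\gamma_o=\varphi^{t_o}\circ\gamma_w\circ\iota_o$, where $\iota_o$ is affine. The intervals $I_o=\iota_o(I)$ are nested, and (\ref{geom}) gives
\begin{equation}\label{past}
|x_a(t)-x_b(t)|\le Ce^{-c(t_o-t)}\qquad(a,b\in I_o,\ 0\le t\le t_o).
\end{equation}

Let $J$ be a large integer and put $L=JT_0$, $\ell=\log J$, $\eps_J=e^{-\sqrt J}$. Consider a node $o$ of level at least $2J$, and let $\hat o$ be its ancestor $J$ levels up. A point $a\in I_o$ is \emph{regular} at a time $t\in[t_o,t_o+T_0]$ if
\begin{align}
|\cE(x_a(t),x_b(s))|&<\eps_J&&\text{for all }b\in I_{\hat o},\ s\in[t-L-\ell,t],\label{R1}\\
|Q_{aa}(t,s)|&<1/J&&\text{for all }s\in[t-L-\ell,t-L].\label{R2}
\end{align}
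The node is \emph{bad} if regularity fails for some such $a$ and $t$. A node receives $B+1$ children if it is expanding and not bad, and none otherwise. Put
\[
e_a(t)=|\lambda_a(t)-1|+\max_{t-L-\ell\le s\le t}|Q_{aa}(t,s)-S(t-s)| .
\]
We write $o_J(1)$ for quantities that tend to zero as $J\to\infty$, uniformly in $N$, $W$, $g$, $w$ and the position in the tree.

Fix $T_0$ large. By Lemmas \ref{iso} and \ref{start} and Gronwall's inequality, for each large $J$ there are $\eps_0>0$ and an event $\Omega_J\subset\Omega_0$, which holds w.h.p., on which the following is true whenever $\|g\|,|w|\le\eps_0$:
\begin{itemize}
\item the first conclusion of Lemma \ref{iso} holds with $H=2L$;
\item all nodes of level at most $5J$ are expanding and not bad;
\item $e_a(t)=o_J(1)$ for $a\in I$ and $2L\le t\le4L$.
\end{itemize}
The rest of this section is deterministic and takes place on $\Omega_J$.

\begin{lemma}\label{single}
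If $a$ is regular throughout $[2L,t)$, then $e_a=o_J(1)$ on $[2L,t]$.
\end{lemma}

\begin{proof}
Otherwise, along a sequence $J\to\infty$, the function $e_a$ first reaches a fixed small value $\eta\le\eta_0$ at a time $t_J\ge4L$. Shift $t_J$ to zero and pass to a limit. By (\ref{R1}) and Lemma \ref{rigid}(a), the limit has $\lambda=1$ and $Q=Q^0$. So there are $s_J$ with $t_J-s_J\to\infty$ and $|Q_{aa}(t_J,s_J)|\to\eta$. By (\ref{R2}), $t_J-s_J<L$.

Since $\ell\to\infty$, a limit $Q$ of $Q_{aa}(t_J+\cdot,s_J+\cdot)$ solves the mean-field equation on all of $(-\infty,0]^2$. Its two multipliers are at least $\frac12$, and $\sup|Q|=\eta$ there. Integrating the equation from $-\infty$ in both variables gives $\eta\le4\Phi(\eta)$, which is false for small $\eta$.
\end{proof}

A \emph{distance matrix} is the matrix of squared distances between points of a Euclidean space.

\begin{lemma}\label{pair}
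Fix $h$ and $m$. Let $o$ be a node of level at least $4J$, and let $a_i=\iota_o(z_i)$ with $z_1,\dots,z_m\in I$. There is a distance matrix $D$ with $c|z_i-z_j|^2-o_J(1)\le D_{ij}\le1$ such that, for $|t|,|s|\le h$,
\[
Q_{a_ia_j}(t_o+t,t_o+s)=Q^{D_{ij}}(t,s)+o_J(1),\qquad \lambda_{a_i}(t_o+t)=1+o_J(1).
\]
Consequently, for large $J$ every node is expanding.
\end{lemma}

\begin{proof}
It suffices to identify the subsequential limits as $J\to\infty$, with $t_o$ shifted to zero. The strict ancestors of $o$ are not bad. By (\ref{R1}), (\ref{past}) and Lemma \ref{single}, each limit of $Q_{a_ia_j}$ satisfies the hypotheses of Lemma \ref{rigid}(b). So it equals $Q^{D_{ij}}$ in the remote past, and $D_{ij}\ge0$ because $Q\le1$. By analyticity this identity, and the identity $\lambda=1$, hold at all real times. The limiting squared distances are
\begin{equation}\label{dist}
2-2\big(1+\tfrac12D_{ij}e^{\kappa t}\big)^{-\nu}.
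\end{equation}
Letting $t\to-\infty$ shows that $D$ is a distance matrix. At $t=0$, admissibility and the smallness of $\delta$ give the bounds on $D_{ij}$.

Now apply (\ref{dist}) at $t=0$ and $t=T_0$ to two points at a small fixed distance. The second derivatives of $\gamma_o$ and $\varphi^{T_0}\gamma_o$ on $I$ are bounded by Cauchy's estimates. We obtain $|(\varphi^{T_0}\gamma_o)'|\ge\frac12e^{\kappa T_0/2}|\gamma_o'|$ on $I$ for large $J$, so $\gamma_o$ is expanding.
\end{proof}

The next lemma is the central step. Many irregular descendants would be nearly orthogonal to each other, and a single operator $\Delta$ cannot be large on all of them.

\begin{lemma}\label{count}
For large $J$, a node $\hat o$ of level at least $4J$ has at most $(3/2)^J$ bad descendants $J$ levels below it.
\end{lemma}

\begin{proof}
Suppose there are more. Measure time from $t_{\hat o}$, write $\eps=\eps_J$, and put $M=\lceil\eps^{-3}\rceil$. Let $J'\asymp J$ be the largest integer with $(B+1)^{J'}\le(5/4)^J$. We can select $M$ bad descendants whose ancestors $J'$ levels up are distinct. In each, choose a point $a$ at which regularity fails, and let $t_a\in[L,L+T_0]$ be the first time of failure. By Lemma \ref{single}, $\lambda_a\ge\frac12$ on $[-L,t_a]$.

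\emph{Step 1: the selected orbits become nearly orthogonal.} Consider a rectangle with lower corner $(t_1,s_1)$, and suppose $|Q_{ab}|\le\eta$ on the two sides through this corner. With $d=\min(t-t_1,s-s_1)$, integration of (\ref{mf}) gives
\begin{equation}\label{duh}
|Q_{ab}(t,s)|\le3\eta e^{-d/2}+\int_{t_1}^t\!\int_{s_1}^se^{-(t-t'+s-s')/2}\big(|\Phi(Q_{ab})|+|\cE|\big)\,ds'\,dt' .
\end{equation}
Suppose also that $|\cE|\le\eps$, and that $\eta$ is so small that $|\Phi(u)|\le|u|/32$ for $|u|\le7\eta+8\eps$. A continuity argument then gives
\begin{equation}\label{small}
|Q_{ab}(t,s)|\le7\eta e^{-d/4}+8\eps .
\end{equation}

Take selected points $a\ne b$. Their last common ancestor has a time $t_0\in[0,L-J'T_0]$. They lie in different children of it, so Lemma \ref{pair} applies there with $D\ge c$. Fix a small $\eta$, then a large constant $h$, and consider the rectangle $[t_0+h,t_a]\times[t_0-h,t_0+h]$. On the side $t=t_0+h$ we have $|Q_{ab}|\le\eta$, because $Q^D\le(\xi/D)^{\nu/2}$. On the side $s=t_0-h$, (\ref{past}) and Lemma \ref{single} give
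\[
|Q_{ab}|\le S(2h)+Ce^{-ch}+o_J(1)\le\eta .
\]
By (\ref{small}), $|Q_{ab}|\le8\eta$ on the side $s=t_0+h$. The same holds with $a$ and $b$ exchanged. We can therefore apply (\ref{small}) on $[t_0+h,t_a]\times[t_0+h,t_b]$, with $8\eta$ in place of $\eta$. On all these rectangles $|\cE|\le\eps$, by (\ref{R1}) for the orbit with the later time. With $L'=J'T_0/2$ we conclude that
\begin{equation}\label{orth}
|Q_{ab}(t_a-u,t_b-u')|\le9\eps\qquad(a\ne b,\ 0\le u,u'\le L').
\end{equation}

\emph{Step 2: few points violate (\ref{R1}).} Let $\Delta$ be the operator of Lemma \ref{iso} for $\gamma_{\hat o}$. Let $\Psi(u)$ be the matrix with the $M$ columns $\psi(x_a(t_a-u))$. By (\ref{orth}), $\|\Psi(u)\|^2\le C+CM\eps^p\le CM\eps^2$. Hence
\[
\|\Psi(u)^{\top}\Delta\Psi(u')\|_{\HS}\le CH^3M\eps^2 .
\]
Apply (\ref{duh}) on the squares of side $L'$ ending at $(t_a,t_b)$, and use Minkowski's inequality. This gives
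\[
\Big(\sum_{a\ne b}Q_{ab}(t_a,t_b)^2\Big)^{1/2}\le CH^3M\eps^2 .
\]
The off-diagonal entries of $\Psi(0)^{\top}\Psi(0)$ are at most $C\eps|Q_{ab}(t_a,t_b)|$ in modulus. So $\|\Psi(0)\|^2\le CH^3M\eps^3$, and
\[
\sum_a|\Delta\psi(x_a(t_a))|^2\le\|\Delta\|_{\HS}^2\|\Psi(0)\|^2\le CH^9M\eps^3 .
\]
A point that violates (\ref{R1}) at time $t_a$ contributes at least $c\eps^2$ to this sum. There are thus at most $CH^9\eps M<M/2$ such points.

\emph{Step 3: few points violate (\ref{R2}).} The set $\{x_b(s):b\in I_{\hat o},\ -\ell\le s\le T_0\}$ has a $1/(2J)$-net of at most $J^C$ points. If $a$ violates (\ref{R2}) at time $t_a$, then $|x_a(t_a)\cdot y|\ge1/(2J)$ for some $y$ in the net. By (\ref{orth}), $\sum_a(x_a(t_a)\cdot y)^2\le1+9M\eps$ for each $y$. So there are at most $4J^{C+2}(1+9M\eps)<M/2$ such points. Together with Step 2, this is a contradiction.
\end{proof}

\begin{proposition}\label{tree}
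For large $J$, every node of level $4J$ is the root of an infinite subtree $\mathcal T$ that has no bad nodes and in which each node has $B$ children.
\end{proposition}

\begin{proof}
We use a weight function in the manner of \cite{ES}. Let $n_d(o)$ count the bad nodes $d$ levels below $o$, and put $\pi(o)=\sum_{d=0}^{J-1}(4/7)^dn_d(o)$. At level $4J$ we have $\pi=0$. If $\pi(o)<1$, then $o$ is not bad and has $B+1$ children. Their weights sum to at most $\frac74\big(\pi(o)+(6/7)^J\big)<2$, by Lemma \ref{count}. So at least $B$ of them again have weight less than one.
\end{proof}

\section{Expansion of an arbitrary subspace}\label{s:exp}

Matrices that each expand many directions can have a product that expands none. We therefore need to expand a subspace about which nothing is known. We shall do this by choosing among many diverging orbits.

Let $T$ be a large multiple of $T_0$, and put
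\[
m=T^8,\qquad k=\lfloor N/T^6\rfloor,\qquad K=T^2k,\qquad n_*=\lceil K/T^4\rceil,\qquad \rho=e^{\kappa T/4}.
\]
Let $\mathcal D$ be the compact set of $m\times m$ distance matrices with off-diagonal entries in $[T^{-C_0},1]$. The constant $C_0=C_0(p)$ is fixed in Section \ref{s:vol}.

A \emph{Ginibre process} with kernel $V$ is a family of $N\times N$ matrices whose entries are independent copies of a centred real Gaussian process with covariance $V/N$. If $V$ is smooth, standard Gaussian estimates show that w.h.p.\ the norms are at most $3\sqrt{\max V}$ throughout $[0,T]$. The \emph{propagator} of $A(t)$ is the solution operator of $\dot v=A(t)v$.

\begin{lemma}\label{free}
Let $A$ be a Ginibre process with kernel $\Phi'(S(t-s))$, and let $t\ge1$. W.h.p.\ the propagator of $A-1$ over a time $t$ has at least $cN/t^3$ singular values larger than $ce^{\kappa t/2}$.
\end{lemma}

\begin{proof}
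Write the kernel as $\langle\beta_t,\beta_s\rangle$ in a real Hilbert space. Expand the propagator in its Dyson series. By asymptotic freeness \cite{Vo}, which for real Gaussian matrices also follows from Wick's formula, its normalized $*$-moments converge in probability to those of $M=e^{-t}\sum_nM_n$. Here $M_n$ is the $n$-fold ordered integral of the circular elements $l(\beta_s)+l'(\beta_s)^*$, and $l,l'$ are creation operators on a full Fock space with $l'^*l=0$.

The $M_n$ are orthogonal in $L^2$, and $\|M_n\|_2\le(Ct)^n/n!$ is the Euclidean norm of the coefficient tensor of $M_n$. Since $l'^*l=0$, the operator $M_n$ is a sum of $n+1$ terms, with $j=0,\dots,n$ creators followed by $n-j$ annihilators. Each term has norm at most $\|M_n\|_2$. Thus $\|M_n\|\le(n+1)\|M_n\|_2$, which is Haagerup's inequality \cite{Ha,KS}. Cutting the series at $n=Ct$ gives $\|M\|\le Ct^{3/2}\|M\|_2$.

Next, $\|M\|_2^2=e^{-2t}R(t,t)$, where $R=1+\int_0^t\!\int_0^s\Phi'(Q^0)R$. In the variables of (\ref{QD}), the function $(\xi+\zeta)^{-\nu-1}$ solves $R_{ts}=\Phi'(Q^0)R$ and lies in $[0,1]$ on the axes. By comparison it is at most $2R$. Hence $\|M\|_2^2\ge ce^{\kappa t}$. The Paley--Zygmund inequality, applied to the squared singular values, finishes the proof.
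\end{proof}

\begin{lemma}\label{ideal}
Let $T$ be large and $D\in\mathcal D$. Let $(A_i(t))_{i\le m}$ be a Ginibre process with kernel $\Phi'(Q^{D_{ij}}(t,s))$, and let $M_i$ be the propagator of $A_i-1$ over $[0,T]$. W.h.p., for every $K$-dimensional subspace $\cV$ there is $i$ such that $M_i|_{\cV}$ has fewer than $n_*$ singular values below $2\rho$.
\end{lemma}

\begin{proof}
\emph{Step 1: each $A_i$ contains an independent short pulse.} We have
\begin{equation}\label{lap}
\Phi'(Q^{D_{ij}})=2p(p+1)\int_0^\infty(\xi e^{-r\xi})(\zeta e^{-r\zeta})\,e^{-rD_{ij}}\,r\,dr .
\end{equation}
The Gaussian kernel matrix $(e^{-rD_{ij}})$ is positive semidefinite. For $r\ge r_0:=T^{C_0+1}$ it is at least $\frac12\mathrm{Id}$, since its off-diagonal entries are at most $e^{-T}$.

Take a smooth $\chi\ge0$ supported in $[n,n+1]$, normalized so that $\theta_0(t)=\xi^{n+1}\int\chi(r)e^{-r\xi}dr$ is a probability density in $t$. Under this density $\xi$ has a mixture of gamma laws, and all its positive and negative moments tend to $1$ as $n\to\infty$. Fix $n=n(p)$ such that $\int\theta_0(t)(e^{2\Lambda|t|}-1)\,dt\le\frac14$. Put $t_*=\kappa^{-1}\log r_0$. Integration by parts gives
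\[
\theta(t):=\theta_0(t-t_*)=\int\chi^{(n)}(r/r_0)\,\xi e^{-r\xi}\,dr .
\]
The integral $\int\chi^{(n)}(r/r_0)^2\,dr/r$ does not depend on $r_0$. By Cauchy--Schwarz, the kernel (\ref{lap}) dominates $c\,\delta_{ij}\theta(t)\theta(s)$ in the positive semidefinite order. With $\eta=e^{-\kappa T/10}$ we may therefore write
\[
A_i(t)=\tilde A_i(t)+\eta\,\theta(t)G_i ,
\]
where the entries of all the $G_i$ are independent $\mathcal N(0,1/N)$ and independent of $\tilde A$. W.h.p.\ $\|G_i\|\le3$ and $\|\tilde A_i-1\|\le\Lambda$.

Let $P_i(t,s)$ be the propagator of $\tilde A_i-1$. Variation of constants gives $M_i=P_i(T,t_*)U_iP_i(t_*,0)$, where
\[
U_i=1+\eta\,\mathcal A_i(G_i)+O(\eta^2),\qquad \mathcal A_i(G)=\int_0^T\theta(t)P_i(t_*,t)\,G\,P_i(t,t_*)\,dt .
\]
For large $T$ the choice of $\theta_0$ gives $\|\mathcal A_i(G)-G\|_{\HS}\le\frac12\|G\|_{\HS}$. Given $\tilde A$, the matrices $\mathcal A_i(G_i)$ are thus independent and Gaussian, with covariance at least $1/(4N)$.

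The propagator of $A_i-1$ over $[t_*,T]$ equals $P_i(T,t_*)(1+O(\eta))$. By Lemma \ref{free}, w.h.p.\ $P_i(T,t_*)$ has $N'=\lceil cN/T^3\rceil$ singular values larger than $T^{-C}e^{\kappa T/2}$. Let $\Pi_i$ project onto the corresponding right singular vectors. From now on we condition on such an $\tilde A$.

\emph{Step 2: union bound.} Suppose the conclusion fails for some $\cV$, the range of an $N\times K$ isometry $Y$. For each $i$ there is an $n_*$-dimensional subspace of $\cV$ on which $M_i$ has norm at most $2\rho$. Let $Z_i$ be an $N\times n_*$ isometry onto its image under $P_i(t_*,0)$. Since $e^{\Lambda t_*}\le T^C$, we have $Z_i=P_i(t_*,0)YR_i$ for a $K\times n_*$ matrix $R_i$ with $\|R_i\|\le T^C$. Also
\[
\|\Pi_iU_iZ_i\|\le T^C\rho\,e^{-\kappa T/2}\le\eta^2 .
\]
Replace $Y$ and the $R_i$ by nearby points of $\eta^3$-nets in operator norm. The number of choices is at most $\eta^{-4NK-4mKn_*}$. The resulting matrices $Z_i'$ have all singular values at least $\frac12$ and satisfy
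\[
\|\Pi_i(1+\eta\,\mathcal A_i(G_i))Z_i'\|\le C\eta^2 .
\]
For a fixed $Z_i'$, this confines $\Pi_i\mathcal A_i(G_i)Z_i'$ to a Euclidean ball of radius $C\eta\sqrt{n_*}$. That matrix is a Gaussian vector of dimension $N'n_*$ with covariance at least $1/(16N)$. Bounding its density shows that the probability is at most $(C\eta\sqrt{N/N'})^{N'n_*}\le\eta^{N'n_*/2}$.

By independence, the total probability is at most $\eta$ raised to the power
\[
\tfrac12mN'n_*-4mKn_*-4NK .
\]
For large $T$ we have $K\le N'/16$ and $mN'n_*\ge cTNK\ge20NK$. So this exponent is at least $NK$.
\end{proof}

We now transfer the result to actual orbits, which depend on $W$. This is possible because its failure probability can be made $e^{-c_TN^2}$, while there are only $e^{C_TN}$ essentially different families of paths.

\begin{proposition}\label{expand}
For large $T$ there is $\eps_1>0$ such that the following holds w.h.p. Let $\|g\|\le\eps_1$, and let $x_1,\dots,x_m$ be orbits such that, for some $D\in\mathcal D$,
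\[
|\lambda(x_i(t))-1|+|x_i(t)\cdot x_j(s)-Q^{D_{ij}}(t,s)|\le\eps_1\qquad(0\le t,s\le T).
\]
Then for every $K$-dimensional subspace $\cV\subset\R^N$ there is $i$ such that $\dd\varphi^T(x_i(0))|_{\cV}$ has at most $25n_*$ singular values below $\rho$. Here $\dd\varphi^T$ is the derivative of the flow of $F$ in $\R^N$.
\end{proposition}

\begin{proof}
For an $m$-tuple $M$ of matrices define, in terms of singular values $s_l$,
\[
\Xi(M)=\sup_{\cV}\min_i\Big(\sum_{l\le K}\big(2\rho-s_l(M_i|_{\cV})\big)_+^2\Big)^{1/2}.
\]
It suffices to prove $\Xi\le5\rho\sqrt{n_*}$ for the derivatives of the flow. The matrices of Lemma \ref{ideal} satisfy $\Xi\le2\rho\sqrt{n_*}$ w.h.p. By the Hoffman--Wielandt inequality for singular values, changing each $M_i$ by at most $u$ in Hilbert--Schmidt norm changes $\Xi$ by at most $u$. A change by $u$ in operator norm changes $\Xi$ by at most $u\sqrt K\le uT^2\sqrt{n_*}$.

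Fix a time grid of small mesh $h$, then a much smaller $h'$, and a finite $h'$-net of $\mathcal D$. Let $y=(y_i(t))$ be deterministic paths on the sphere, constant between grid times. Assume that their inner products at grid times are within $C_Th'$ of $Q^{D_{ij}}$, for some $D$ in the net. Let $M_i^y$ be the propagator of $\dd(W\psi)(y_i(t))-1$.

On the orthogonal complement of the points $y_i(t)$, the matrices $\dd(W\psi)(y_i(t))$ have the law of a Ginibre process with kernel $\Phi'(y_i(t)\cdot y_j(s))$. The number of remaining columns is bounded. Replacing them by independent columns of that law changes $M_i^y$ w.h.p.\ by a matrix whose Hilbert--Schmidt norm is bounded as $N\to\infty$. Couple the resulting process with the process $A$ of Lemma \ref{ideal} through the square roots of their covariance matrices on the grid. A Gaussian matrix with entry variance $v/N$ has expected norm at most $2\sqrt v$. So the expected integral of the norm of the difference of the two processes is as small as we wish, if $h$ and then $h'$ are small. For large $N$ it follows that
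\[
\mathbb P\big(\Xi(M^y)\le3\rho\sqrt{n_*}\big)\ge\tfrac23\quad\text{uniformly in }y .
\]

On $\Omega_0$ the map $W\mapsto\Xi(M^y)$ is $C_T$-Lipschitz for the Hilbert--Schmidt norm. Gaussian concentration, applied to a Lipschitz extension, gives
\[
\mathbb P\big(\Omega_0,\ \Xi(M^y)>4\rho\sqrt{n_*}\big)\le e^{-c_TN^2}.
\]
So w.h.p.\ $\Xi(M^y)\le4\rho\sqrt{n_*}$ for all $y$ in an $h'$-net of such families, since this net has only exponentially many elements in $N$.

For small $\eps_1$, the given orbits are within $C(h+h')$ of a family $y$ in this net. Finally,
\[
\dd F=\dd f-\lambda-x\,(f+\dd f^{\top}x)^{\top}.
\]
The last term has rank one, and it changes the propagator by at most $C_T$ in Hilbert--Schmidt norm. The other terms differ from $\dd(W\psi)(y_i)-1$ by at most $C(h+h'+\eps_1)$ in operator norm. The total change of $\Xi$ is at most $\rho\sqrt{n_*}$.
\end{proof}

\section{Growth of volumes: proof of Theorem \ref{main} and Corollary \ref{cor}}\label{s:vol}

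Let $w$ range over a small cube in the span of $e_3,\dots,e_{k+1}$, with $|w|\le\eps_0$. Then $\Sigma(a,w)=\gamma_w(a)$ is a $k$-dimensional piece of the sphere. Fix $w$ and a tree $\mathcal T$ from Proposition \ref{tree}. For $o\in\mathcal T$, let $Y_o(z)$ be the $N\times k$ Jacobian matrix of $\varphi^{t_o}\circ\Sigma$ at $(\iota_o(z),w)$. It is holomorphic and has rank $k$ on the closed unit disc. Hence the logarithm of the volume element,
\[
u_o=\tfrac12\log\det Y_o^*Y_o ,
\]
is smooth and subharmonic. The use of subharmonicity to bound exponents from below goes back to Herman \cite{He}. Here it controls how fast the tangent spaces turn along the arc.

For a subharmonic $u$ put $\fd(u)=\max u-\int_Iu$, with the maximum taken over the closed unit disc. The function $\max u-u$ is nonnegative, and it is at most $\fd(u)$ somewhere on $I$. The Riesz decomposition and Harnack's inequality give, on $|z|\le\frac12$,
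\begin{equation}\label{riesz}
u(z)=\max u+h(z)+\int\log|z-z'|\,d\mu(z'),\qquad \|\mu\|+\sup(|h|+|\nabla h|)\le C_1\fd(u).
\end{equation}
Here $h$ is harmonic, $\mu$ is a positive measure on the unit disc, and $C_1$ is an absolute constant.

The functional $\fd$ is sublinear. Its value on $z\mapsto\log|c_i+r_iz-z'|$ is at most an absolute constant times $\min(1,r_i/|c_i-z'|)$. By (\ref{geom}) these minima sum to at most $2$, and $\sum_ir_i\le1$. Therefore
\[
\sum_i\fd\big(u(c_i+r_i\,\cdot)\big)\le C_2\,\fd(u),
\]
where $C_2$ is absolute and does not depend on $B$. We now fix $B\ge\max(2,2C_2)$.

The function $u_{o'}$ of the $i$th child differs from $u_o(c_i+r_i\,\cdot)$ by at most $\Lambda T_0k$. It follows that
\begin{align}
\fd(u_{o'})&\le C_2\,\fd(u_o)+2\Lambda T_0k&&\text{for every child }o',\label{all}\\
\fd(u_{o'})&\le\tfrac12\,\fd(u_o)+2\Lambda T_0k&&\text{for some child }o'\in\mathcal T.\label{some}
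\end{align}
Call $o$ \emph{flat} if $\fd(u_o)\le6\Lambda T_0k$. A descent along (\ref{some}) reaches a flat node in $O(\log(2+\fd(u_o)/k))$ steps and then stays flat.

\begin{lemma}\label{step}
Let $T$ be large, then $J$ large and $\eps_0$ small. On the intersection of $\Omega_J$ with the event of Proposition \ref{expand}, every flat $o\in\mathcal T$ has a flat descendant $o'\in\mathcal T$ with
\[
t_{o'}=t_o+T,\qquad \max u_{o'}\ge\max u_o+\kappa Tk/5 .
\]
\end{lemma}

\begin{proof}
\emph{Choice of $m$ orbits.} Take $2m$ nodes of $\mathcal T$ lying $\lceil\log_B2m\rceil$ levels below $o$. By (\ref{all}) they have $\fd\le T^Ck$. From each of them descend along (\ref{some}) to a node of time $t_o+T$, which is flat. In the coordinate of $o$, the $2m$ resulting intervals have mutual distances at least $T^{-C}$ and lengths at least $e^{-CT}$.

For any $z'$, the mean of $\log(1/|z-z'|)$ is at most $CT$ on the interval nearest to $z'$, and at most $C\log T$ on the others. By (\ref{riesz}), the means of $\max u_o-u_o$ on the $2m$ intervals sum to at most $Ckm\log T$. So $m$ of the intervals contain points $z_1,\dots,z_m$ with
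\begin{equation}\label{pts}
u_o(z_i)\ge\max u_o-Ck\log T .
\end{equation}
By Lemma \ref{pair}, for large $J$ the orbits of the points $\gamma_o(z_i)$ satisfy the hypothesis of Proposition \ref{expand}. The exponent $C_0$ comes from the separation $T^{-C}$ and depends only on $p$.

\emph{Choice of $\cV$.} We use matrix spectral factorization \cite{WM,GK}. It states that a smooth positive definite matrix function on the circle equals $O^*O$, where $O$ and $O^{-1}$ are holomorphic in the disc and continuous up to the boundary. Apply this to $Y_o^*Y_o$, and put $\Theta=Y_oO^{-1}$. Then $\|\Theta\|\le1$ by the maximum principle. The function $\log|\det O|$ is harmonic with boundary values $u_o$, so
\[
\tfrac12\log\det\Theta^*\Theta=u_o-\log|\det O|\ge u_o-\max u_o .
\]
By (\ref{pts}), $\Theta(z_i)$ has at most $CkT^{-1}\log T$ singular values below $e^{-T}$.

Let $\cV$ be a $K$-dimensional space containing the real and imaginary parts of the columns of the first $\lfloor T^2/2\rfloor$ Taylor coefficients of $\Theta$. On $I$ the Taylor remainder has norm at most $4\cdot2^{-T^2/2}$. Hence the complex range of $Y_o(z_i)$ has a subspace of codimension at most $CkT^{-1}\log T$ whose unit vectors lie within $e^{-\Lambda T}$ of $\cV\otimes\C$.

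\emph{Growth.} Take the index $i$ that Proposition \ref{expand} assigns to $\cV$. After imposing $25n_*\le Ck/T^2$ further linear conditions, we obtain a subspace of the range of $Y_o(z_i)$ on which $\dd\varphi^T$ expands every vector by at least $\rho/2$. Its codimension is at most $CkT^{-1}\log T$. All singular values of $\dd\varphi^T$ are at least $e^{-\Lambda T}$. So the logarithm of the volume element at $z_i$ increases by at least $\kappa Tk/4-Ck\log T$. Together with (\ref{pts}), this proves the lemma for the node whose interval contains $z_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $T=T(p)$ as in Lemma \ref{step}. Take $J$ large in terms of $T$ and $\eps$, and then $\eps_0$ small. We work on the event of that lemma, which holds w.h.p., and keep $N$, $W$ and $g$ fixed. Constants $c_N,C_N$ below may depend on all these parameters, but not on $n$ or $w$.

At level $4J$ the functions $u_o$ are bounded uniformly in $w$. So there is a time $t_1$, independent of $w$, at which each tree has a flat node $o_0$ with $\max u_{o_0}\ge-C_N$. Lemma \ref{step} then gives nested flat nodes $o_n$ of times $t_1+nT$, with
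\[
\int_Iu_{o_n}\ge\kappa knT/5-C_N,\qquad |I_{o_n}|\ge c_Ne^{-CnT}.
\]

Let $U$ be the closed set of points satisfying the inequalities in (iii) for $-1/\eps\le t\le0$. Let $X$ be the set of points whose entire orbit lies in $U$. Then $X$ is compact and invariant, and it satisfies (iii). Let $\Sigma_n$ be the closed set of parameters $(a,w)$ whose orbit lies in $U$ during $[t_1,t_1+nT]$. Recall that $|F(x)|^2=\Phi(1)+\cE(x,x)-\lambda(x)^2$. By (\ref{R1}) and Lemma \ref{single}, $\Sigma_n$ contains $I_{o_n}\times\{w\}$ for every $w$. Jensen's inequality and Fubini's theorem give
\begin{equation}\label{vol}
\operatorname{vol}_k\big(\varphi^{t_1+nT}\circ\Sigma|_{\Sigma_n}\big)\ge c_N\exp\big((\kappa k/5-C)nT\big)\qquad\text{for all }n .
\end{equation}

We now use Yomdin's local volume estimate \cite{Yo,Gr}. Let $\phi$ be a $C^\infty$ self-map of a compact manifold, and let $\Sigma'$ be a $C^\infty$ map of a $k$-dimensional cube into it. For every $\eta>0$ there are $r>0$ and $C'$ such that, for all $n$ and $x$, the volume of $\phi^n\circ\Sigma'$ over the preimage of
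\[
\{y:\operatorname{dist}(\phi^iy,\phi^ix)\le r\text{ for }0\le i\le n\}
\]
is at most $C'e^{\eta n}$. Take $\phi=\varphi^T$, $\Sigma'=\varphi^{t_1}\circ\Sigma$ and $\eta=1$. By (\ref{vol}), the set $\Sigma'(\Sigma_n)$ contains at least $c_N\exp((\kappa k/5-C)nT)$ points whose $\phi$-orbits up to time $n$ are $r$-separated.

Misiurewicz's proof of the variational principle \cite[Theorem 8.6]{Wa} now gives a $\phi$-invariant measure of entropy at least $(\kappa k/5-C)T$, as a limit of the empirical measures of these orbit segments. This measure is carried by the closed set $\bigcap_{0\le s\le T}\varphi^{-s}U$, and hence by $X$. For large $N$ we obtain
\[
\htop(\varphi|_X)\ge\kappa k/5-C>2c_1N,\qquad c_1=\frac{\kappa}{12\,T^6}.
\]

By the variational principle, $X$ carries an ergodic measure of the flow with entropy at least $2c_1N$. Ruelle's inequality \cite{Ru} bounds the entropy by the sum of the positive Lyapunov exponents, each of which is at most $\Lambda$. So at least $c_1N/\Lambda$ exponents exceed $c_1$. The same two results give $\htop(\varphi)\le\Lambda N$. This proves (i) and (ii), with constants independent of $\eps$.
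\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(a) Multiplying $f$ by $\sqrt{3/2}/J_2$ multiplies the entropy by the same factor. The new field has the form $W\psi+g$ with $p=2$. The net bound that defines $\Omega_0$ gives, w.h.p.,
\[
\|g\|\le C\big(\sigma+(1+|\alpha_1|)J_1+|\alpha_2|J_2\big)/J_2 .
\]
So Theorem \ref{main} applies.

(b) Write $f=h+\tilde f$. W.h.p.\ $\tilde f$ and $\dd\tilde f$ are bounded on the unit ball by some $A<|h|/4$. The height $q=x\cdot h/|h|$ satisfies $\dot q\ge|h|(1-q^2)-A$, which is positive for $|q|\le\frac12$. For two distinct orbits,
\[
\Big|\frac{d}{dt}\log|x-y|+\frac{\lambda(x)+\lambda(y)}2\Big|\le A,\qquad \big|\lambda-|h|q\big|\le A .
\]
Thus the flow maps the cap $q\ge\frac12$ into itself and contracts it. The reversed flow does the same on the cap $q\le-\frac12$. The non-wandering set consists of one equilibrium in each cap, and so $\htop=0$.
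\end{proof}

\end{document}
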